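\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumitem}
\usepackage{hyperref}
\setlist[enumerate]{label=(\roman*)}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pps}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{prob}[thm]{Problem}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\mf}{\mathfrak}
\newcommand{\gen}[1]{\langle #1\rangle}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\per}{per}

\title[Reidemeister numbers and small centralizers]{Finite Reidemeister numbers, small centralizers, and solubility}
\author{Claude}
\date{Autonomous unpublished manuscript}

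\begin{document}
\begin{abstract}
We prove that if a finite group has an automorphism of order $n$ with $m$ fixed points, then the index and the derived length of its soluble radical are bounded in terms of $m$ and $n$. No coprimality is assumed. It follows that a residually finite group is virtually soluble as soon as it has an automorphism of finite order with finite Reidemeister number, and that a locally finite group is virtually soluble as soon as one of its elements has finite centralizer.
\end{abstract}
\maketitle

\section{Introduction}

Let $\varphi$ be an automorphism of a group $G$. Elements $x,y\in G$ are \emph{$\varphi$-conjugate} if $y=gx\varphi(g)^{-1}$ for some $g\in G$. The number of classes of this relation is the \emph{Reidemeister number} $R(\varphi)$, and $G$ has \emph{property $R_\infty$} if $R(\varphi)=\infty$ for every $\varphi$.

A finite Reidemeister number tends to force solubility. The model is Steinberg's theorem for connected linear algebraic groups \cite[\S10]{Ste}. Macedo Lins de Araujo and Santos Rego \cite{LS} ask how the Reidemeister numbers of an $S$-arithmetic group constrain its structure. As a partial answer they quote a theorem of Jabara \cite[Theorem~C]{Jab}: a finitely generated linear group is virtually soluble if $R(\varphi)<\infty$ for some $\varphi$ of finite order. Our first theorem shows that residual finiteness is all that is needed.

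\begin{thm}\label{thm:A}
Let $G$ be a residually finite group and let $\varphi$ be an automorphism whose image in $\Out(G)$ has finite order. If $R(\varphi)<\infty$, then $G$ is virtually soluble. In particular, a residually finite group with periodic outer automorphism group is virtually soluble or has property $R_\infty$.
\end{thm}

The group is not assumed to be finitely generated. Besides the linear case, the conclusion was known for automorphisms of prime order \cite{Jab} and for groups of finite upper rank \cite{Tro}. The analogous statement for arbitrary automorphisms of finitely generated residually finite groups was put forward by Fel'shtyn and Troitsky \cite{FT}.

Theorem~\ref{thm:A} is deduced from our main result, which concerns finite groups.

\begin{thm}\label{thm:B}
Let $G$ be a finite group with an automorphism of order $n$ that has $m$ fixed points. Then the index and the derived length of the soluble radical of $G$ are bounded in terms of $m$ and $n$.
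\end{thm}

For inner automorphisms, this says that the order of a single centralizer bounds both the index and the derived length of the soluble radical. In Section~\ref{sec:app} we conclude that a locally finite group containing an element with finite centralizer is virtually soluble, and so is a profinite group with a conjugacy class of positive measure.

We recall what was known. Hartley \cite{Har} bounded the index of the radical, using the classification of finite simple groups, and Khukhro \cite{Kh25} recently bounded its Fitting height. This leaves the case of a $p$-group. There the derived length had been bounded when $n$ is prime (Higman \cite{Hig} for $m=1$, Khukhro \cite{Kh90} in general), when $n=4$ (Kov\'acs \cite{Kov} for $m=1$, Makarenko and Khukhro \cite{MK4} in general), and when $n$ is a power of $p$ (Shalev \cite{Sha}; see also \cite{KhB}). For $n$ a power of $2$ there is a conditional result \cite{KMS}. The Lie ring analogue holds for every $n$, by theorems of Kreknin \cite{Kre} and of Makarenko and Khukhro \cite{MK}. However, the Lie ring of a $p$-group may have much smaller derived length than the group, and the problem for groups is recorded as open in \cite{Kh25}.

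We need the fixed-point-free case $m=1$ along the way. As we know of no published proof (see \cite{BM,Kh25}), we treat it in parallel with the general case. If $p\nmid n$, one passes from $m=1$ to arbitrary $m$ at once, because fixed points can then occur in only $\log_2 m$ factors of the derived series. If $p\mid n$, there is no such reduction. Fixed points may occur in every factor, and the $p'$-part of the automorphism may have an arbitrarily large centralizer.

Our method is to study how the group acts on modules in which the $p'$-part of the automorphism misses an eigenvalue, by induction on the number of eigenvalues that occur. The Lie ring theorems are used only to compare the nilpotency indices of various normal subgroups on such a module. Two comparisons of this kind pull in opposite directions, and together they give the bound.

Some steps use compactness, so we obtain no explicit bounds. We also leave the following questions open. The Lie algebra version of the first one has a positive answer \cite{MK}.

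\begin{prob}
In Theorem~\ref{thm:B}, is there a subgroup of index bounded in terms of $m$ and $n$ whose derived length is bounded in terms of $n$ alone?
\end{prob}

\begin{prob}
Does every finitely generated residually-$p$ group that is not virtually soluble have property $R_\infty$?
\end{prob}

Section~\ref{sec:aux} collects tools and introduces the $p$-groups that we work with. Section~\ref{sec:comm} proves the statement about commutative algebras that drives the induction, and Section~\ref{sec:PI} treats the one configuration that it does not cover. Theorem~\ref{thm:B} is proved in Section~\ref{sec:main} and applied in Section~\ref{sec:app}. The proof of Theorem~\ref{thm:A} is in Section~\ref{sec:final}.

\section{Auxiliary results, and the groups under consideration}\label{sec:aux}

From now on all actions are on the right, $x^g=g^{-1}xg$ and $[x,y]=x^{-1}x^y$. We write $G^{(k)}$ and $\gamma_k(G)$ for the terms of the derived and lower central series, and $\delta_k$ for the $k$-th derived word, which has $2^k$ variables. A set of operators is \emph{nilpotent of index $c$} if all products of $c$ of its elements vanish.

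\subsection{General facts}
The first lemma is standard; see \cite{KhB}. Part (ii) is the Schur--Zassenhaus theorem applied in $\gen{\psi,\psi^g}$.

\begin{lem}\label{lem:std}
\begin{enumerate}
\item An automorphism of a finite group $G$ has no more fixed points on an invariant section than on $G$. If its order is prime to $|G|$, the fixed points in a section are images of fixed points.
\item Let $\psi$ be a $p'$-element of a finite group with normal Sylow $p$-subgroup $P$. Every $g\in P$ can be written as $g=ch$ with $c\in C_P(\psi)$ and $h\in P\cap\gen{\psi,\psi^g}$.
\item A group of automorphisms that centralizes the factors of a normal series of length $t$ is nilpotent of class less than $t$.
\end{enumerate}
\end{lem}

\begin{thm}\label{thm:Lie}
Let $L$ be a Lie ring with an automorphism $\varphi$ such that $\varphi^n=1$.
\begin{enumerate}
\item \textup{(\cite{Kre}, \cite[Chapter~7]{KhB})} The ideal generated by $C_L(\varphi)$ contains $(nL)^{(2^n)}$.
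\item \textup{(\cite{MK,KM})} Suppose $L$ is an algebra over a field, $\varphi$ is linear and $\dim C_L(\varphi)\le b$. Then $L$ has an ideal, invariant under all algebra automorphisms, whose derived length is bounded in terms of $n$ and whose codimension is bounded in terms of $b$ and $n$.
\end{enumerate}
\end{thm}

\begin{lem}\label{lem:multi}
Let $G$ be a nilpotent group generated by a set $X$. Then $G^{(k)}$ is generated by the values of $\delta_k$ on left-normed commutators \textup(of any length $\ge1$\textup) in elements of $X$. Each such commutator is a product of at most two conjugates of elements of $X^{\pm1}$.
\end{lem}

\begin{proof}
Put $D^0_w=\gamma_w(G)$, and let $D^{k+1}_w$ be the product of the subgroups $[D^k_u,D^k_v]$ with $u+v=w$ and $u,v\ge2^k$. By the three subgroup lemma, $(D^k_w)_{w\ge 2^k}$ is a $G$-central series of $G^{(k)}$. So commutation induces bilinear maps from $D^k_u/D^k_{u+1}\times D^k_v/D^k_{v+1}$ to $D^{k+1}_{u+v}/D^{k+1}_{u+v+1}$. By induction on $k$, every factor is generated by values of the stated kind. Finally, $[y,x]=(x^{-1})^yx$.
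\end{proof}

Part (i) of the next lemma is Steinberg's argument \cite[\S10]{Ste}, and part (ii) is familiar from the theory of finitary linear groups.

\begin{lem}\label{lem:linear}
Let $\K$ be an algebraically closed field.
\begin{enumerate}
\item Suppose $(h\varphi)^N=1$ in $H\rtimes\gen\varphi$ for all $h\in H$. Then the image of $H$ in any finite-dimensional representation over $\K$ is virtually soluble.
\item Let $H\le\GL_j(\K)$ be soluble, irreducible and generated by elements $x$ with $\operatorname{rank}(x-1)\le\kappa$, where $\kappa\ge1$. Then $j\le4\kappa$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) After inducing, we may assume that $\varphi$ acts in the representation. The identity passes to the Zariski closure of $H$. Suppose the identity component of the closure has a nontrivial semisimple quotient by its radical. Some $h\varphi$ normalizes a Borel subgroup of this quotient and a maximal torus in it. It then centralizes the one-dimensional torus given by the sum of the positive coroots. For $t$ in this torus we get $1=(th\varphi)^N=t^N$, which is absurd.

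(ii) If $H$ is imprimitive, choose a system of at least two blocks that $H$ permutes primitively. A nontrivial element of a soluble primitive permutation group moves at least half of the points. Hence some generator has $\operatorname{rank}(x-1)\ge j/4$.

If $H$ is primitive and $j>1$, its abelian normal subgroups are scalar. Let $E$ be the last nonabelian term of its derived series. There are $y\in E$ and a generator $x$ with $z=[y,x]\ne1$, and $\operatorname{rank}(z-1)\le2\kappa$. Since $E'$ and $Z(E)$ are scalar, $z$ is either scalar or conjugate to $\lambda z$ for some $\lambda\neq1$. In both cases $\operatorname{rank}(z-1)\ge j/2$.
\end{proof}

\subsection{Admissible groups}
Let a cyclic group $\gen\varphi$ of order $n$ act, not necessarily faithfully, on a finite $p$-group $G$, and put $\Gamma=G\rtimes\gen\varphi$. Let $\sigma$ be the $p'$-part of $\varphi$, let $q$ be its order and put $\Sigma=\gen\sigma$.

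Suppose $|C_G(\varphi)|\le m$ and put $\rho=n\lceil\log_2m\rceil$. If $V$ is a $\varphi$-invariant elementary abelian section of $G$, then
\begin{equation}\label{eq:rho}
\dim C_V(\sigma)\le\rho.
\end{equation}
Indeed, $\varphi$ is unipotent on $C_V(\sigma)$, with at most $\log_2m$ Jordan blocks, each of size at most $n$.

Fix $m$, $n$ and a multiple $N$ of $n$. Let $\omega$ denote a primitive $q$-th root of unity. We call $G$ \emph{admissible} in either of the following two cases. Each case comes with a coefficient ring $\cO$ and with a series $(K_j)$ in every subgroup $K$.
\begin{itemize}
\item[(I)] We have $\varphi=\sigma$ and $C_G(\varphi)=1$. Here $\cO=\Z_p[\omega]$ and $K_j=\gamma_j(K)$.
\item[(II)] We have $|C_G(\varphi)|\le m$ and $(g\varphi)^N=1$ for all $g\in G$. Here $\cO=\F_p[\omega]$ and $K_j$ is the $j$-th dimension subgroup of $K$ modulo $p$.
\end{itemize}
Each case passes to $\varphi$-invariant sections. The identity $(g\varphi)^N=1$ also holds in case (I), since $g\varphi$ is then conjugate to $\varphi$. In both cases $[K_i,K_j]\le K_{i+j}$ and $(K_i)_j\le K_{ij}$. Moreover $x-1\in I(K)^j$ for $x\in K_j$, where $I(K)$ is the augmentation ideal of $\cO K$. In statements about admissible groups, \emph{bounded} means bounded in terms of $m$, $n$ and $N$.

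A \emph{module} is a finite $\cO\Gamma$-module. It decomposes as
\[
W=\bigoplus_{s\in\Z/q}W_s,\qquad W_s=\{w\in W: w\sigma=\omega^sw\},
\]
and its \emph{weights} are the $s$ with $W_s\ne0$. We call $W$ \emph{$b$-thin} if $W_0=0$ in case (I), and if $\dim W_0\le b$ in case (II). By \eqref{eq:rho}, $V\otimes\cO$ is $\rho$-thin for every $\varphi$-invariant abelian section $V$ of $G$.

Theorem~\ref{thm:Lie}, applied to $\sigma$, gives the following. In case (II), note that $G$ acts unipotently on the quotient by the ideal.

\begin{lem}\label{lem:Lstar}
There is $d=d(n)$ with the following property. Let $L$ be a $b$-thin module which is a Lie $\cO$-algebra, with $\Gamma$ acting by automorphisms. Then $L$ has a $\Gamma$-invariant ideal $L^*$ of derived length at most $d$ such that $I(G)^a$ annihilates $L/L^*$, where $a=a(b,n)$.
\end{lem}

It will be essential that $d$ does not depend on $b$.

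\begin{lem}\label{lem:margin}
For every positive integer $c$ there is $k$, depending only on $c,m,n$, such that $G^{(k)}\le G_{c2^k}$ for all admissible $G$.
\end{lem}

\begin{proof}
For $j\ge1$ consider the graded Lie algebra
\[
L=\bigoplus_{i=1}^{2^d}(G_{ij}/G_{(i+1)j})\otimes\cO,
\]
in which brackets of degree above $2^d$ are zero. It is $2^d\rho$-thin for every $j$. With $a$ as in Lemma~\ref{lem:Lstar}, the image of $\gamma_{j+a}(G)$ in degree one lies in $L^*$. Hence $\gamma_{j+a}(G)^{(d)}\le G_{(2^d+1)j}$. Choose $j>2^da$ with $j+a=2^h$ for some $h$, and put $l=h+d$. Then $G^{(l)}\le G_{2^l+1}$. Applying this repeatedly gives $G^{(il)}\le G_{(2^l+1)^i}$, and it remains to take $i$ large.
\end{proof}

\begin{lem}\label{lem:fitting}
Let $G$ be admissible and generated by abelian normal subgroups. In case \textup{(II)} assume that these have exponent at most $pc$. Then the derived length of $G$ is bounded in terms of $c,m,n$.
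\end{lem}

\begin{proof}
Every commutator in elements of the given subgroups lies in one of them. By Lemma~\ref{lem:multi}, it suffices to find $k$ such that $K^{(k)}=1$ whenever $K$ is the product of $2^k$ of the subgroups and their $\gen\varphi$-conjugates. Such a $K$ has class at most $2^kn$. In case (II), $K_j/K_{j+1}$ is generated by the elements $x^{p^e}$, where $x$ is a commutator of length $j/p^e$ in elements of those subgroups, and $x^{p^e}=1$ if $p^e>c$. So in both cases $K_j=1$ for $j>2^knc$. Now apply Lemma~\ref{lem:margin} to $K$.
\end{proof}

\section{Commutative algebras with few weights}\label{sec:comm}

In this section there is no hypothesis on fixed points. Let $\Delta=P\rtimes\Sigma$, where $P$ is any finite $p$-group; the group $\Gamma$ is of this form. Let $W$ be a finite $\cO\Delta$-module, and let $A\subseteq\End_\cO(W)$ be a commutative unital subalgebra normalized by $\Delta$. Then $W_sA_t\subseteq W_{s+t}$.

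For $Y\subseteq\Delta$, let $J_Y$ be the ideal of $A$ generated by all $a^y-a$ with $a\in A$ and $y\in Y$. It depends only on the subgroup generated by $Y$. We write $\gen{\mf a}$ for the smallest $\Delta$-invariant ideal containing $\mf a$.

\begin{thm}\label{thm:comm}
There is $c=c(q)$ with the following property. If $W$ has at most $r$ weights, where $1\le r<q$, then there are $\Delta$-invariant ideals $\mf a_1,\dots,\mf a_c$ of $A$ with product zero such that, for every $i$,
\begin{enumerate}
\item $A/\mf a_i$ has at most $r$ weights, and
\item $J_\psi^c\subseteq\mf a_i$ for some $1\ne\psi\in\Sigma$.
\end{enumerate}
\end{thm}

The point of (i) is that the weights of $A$ are a priori only known to be differences of weights of $W$.

\subsection{Complements in general position}
For a $p'$-element $t\in\Delta$ and a complement $\Theta$ of $P$, let $t(\Theta)$ be the unique element of $\Theta\cap tP$.

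\begin{lem}\label{lem:complements}
Let $t_1,\dots,t_k$ be $p'$-elements of $\Delta$. There is a set $\cC$ of complements, of size bounded in terms of $k$ and $q$, with the following property. If a subgroup $Y$ contains none of the $t_i$, then for some $\Theta\in\cC$ it contains none of the $t_i(\Theta)$.
\end{lem}

\begin{proof}
We use induction on $k$, the case $k=0$ being trivial. Every $p'$-subgroup lies in a complement, so we may assume $\Delta=\gen{t_1,\dots,t_k}$. We first find, for each maximal subgroup $M$, a bounded set $\cC_M$ that works for all $Y\le M$.

If $P\le M$, choose $t_i\notin M$. Then $t_i(\Theta)\notin M$ for all $\Theta$, and we apply induction to the remaining elements.

Otherwise let $M_0$ be the core of $M$. It contains $P\cap M$, and $M/M_0$ is a cyclic $p'$-group acting faithfully and irreducibly on $PM_0/M_0$. It is nontrivial because $\Delta$ is generated by $p'$-elements. So $\Delta/M_0$ is a Frobenius group, and $M\cap M^x=M_0$ for a fixed $x\notin M$. Not all the $t_i$ lie in $PM_0$, and those that do lie in $M_0$. Apply induction to these in $M_0$, and extend each resulting complement to a Hall $p'$-subgroup $\Theta$ of $M^x$. For the other $t_i$ we have $t_i(\Theta)\in M^x\setminus M_0$, so $t_i(\Theta)\notin M$. This defines $\cC_M$.

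For each $X\subseteq\Delta$ generating a proper subgroup, choose a maximal subgroup $M(X)\supseteq X$. Put $\cC_0=\emptyset$. Given $\cC_j$, let $T_j$ be the set of all $t_i(\Theta)$ with $\Theta\in\cC_j$, and let $\cC_{j+1}$ be the union of $\cC_j$ and all $\cC_{M(X)}$ with $X\subseteq T_j$.

Suppose $Y$ contains no $t_i$ and that $\cC_{j+1}$ fails for $Y$. Put $M=M(Y\cap T_j)$. As $\cC_M$ works for $Y\cap M$, we have $Y\cap T_{j+1}\not\subseteq M$. Since $M$ contains the Frattini subgroup $\Phi(P)$, it follows that
\[
\gen{Y\cap T_j}\Phi(P)<\gen{Y\cap T_{j+1}}\Phi(P).
\]
But $P$ is generated by $kq$ elements, so chains of subgroups in $\Delta/\Phi(P)$ have length less than $kq+q$. Thus $\cC=\cC_{kq+q}$ works.
\end{proof}

\begin{lem}\label{lem:generic}
Let $T\subseteq\Sigma$ and $\mf j=\prod_{\tau\in T}J_\tau$. For every $k$ there is $k'=k'(k,q)$ such that $\prod_{\tau\in T}\gen{J_\tau^{k'}}\subseteq\gen{\mf j^k}$.
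\end{lem}

\begin{proof}
We may assume $T\neq\emptyset$. Choose elements $g_\tau\in P$ and put $\mf j'=\prod_\tau J_\tau^{g_\tau}$. We must show that a bounded power of $\mf j'$ lies in $\gen{\mf j^k}$.

All complements are conjugate to $\Sigma$. So Lemma~\ref{lem:complements} gives a bounded set $X\subseteq P$ such that, for every map $\iota\colon X\to T$, the subgroup $\gen{\iota(g)^g:g\in X}$ contains some $\tau^{g_\tau}$. Hence $\mf j'\subseteq\sum_{g\in X}J_{\iota(g)}^g$. Multiply these inclusions over all $\iota$ and expand. In each summand there is a $g$ for which all the factors $J_\tau^g$, $\tau\in T$, occur. Otherwise the missing factors would define a map $\iota$ contributing no factor. So a bounded power of $\mf j'$ lies in $\sum_{g\in X}\mf j^g$, and the claim follows.
\end{proof}

\subsection{Ideals invariant under a centralizer}

\begin{lem}\label{lem:C}
Let $\psi\in\Sigma$ and let $\mf a,\mf b$ be $C_P(\psi)$-invariant ideals of $A$, or of a quotient of $A$ by a $\Delta$-invariant ideal. Let $g\in P$.
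\begin{enumerate}
\item For every $k$ we have $(\mf b^{2k})^g\subseteq\mf b+\gen{J_\psi^k}$.
\item If $\psi$ acts on each of $\mf a$ and $\mf b$ as a power of $\omega$, then $\mf a^g\mf b\subseteq\mf a\cap\mf b$.
\end{enumerate}
\end{lem}

\begin{proof}
By Lemma~\ref{lem:std}(ii) we may assume that $g\in E=\gen{\psi,\psi^g}$. The group $E$ acts trivially modulo $J_\psi+J_\psi^g$. So $\mf b^g\subseteq\mf b+J_\psi+J_\psi^g$, which gives (i).

For (ii), let $x\in\mf a^g\cap\mf b$. Both $\psi$ and $\psi^g$ multiply $x$ by powers of $\omega$, so $E$ induces a $p'$-group on $\cO x$. Therefore $g$ fixes $x$, and $x\in\mf a$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:comm}}
We may fix a set $S\subseteq\Z/q$ of size $r$ and consider only modules whose weights lie in $S$. To obtain uniform bounds we treat all triples $(\Delta,W,A)$ simultaneously, taking one from each isomorphism class, for all $p\nmid q$ and both coefficient rings. In this proof an \emph{ideal} is a choice of an ideal in each $A$. Operations and inclusions are taken componentwise, and exponents do not depend on the component.

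Call a $\Delta$-invariant ideal \emph{good} if it satisfies (i) and contains a power of $J_\psi$ for some $\psi\ne1$. We must show that some finite product of good ideals is zero. Suppose not. By Zorn's lemma there is a maximal multiplicatively closed set $\cF$ of $\Delta$-invariant ideals that contains all good ideals and does not contain $0$. By maximality, a $\Delta$-invariant ideal $\mf b$ lies outside $\cF$ if and only if $\mf b^j\mf f=0$ for some $j\geq 1$ and $\mf f\in\cF$.

Call an ideal $\mf a$ \emph{small} if $\gen{\mf a}\notin\cF$, and \emph{negligible} if some power of it is small. Both properties pass to subideals and finite sums.

\smallskip
\emph{Step 1: notation.} The $\tau\in\Sigma$ with $J_\tau$ negligible form a subgroup $\Psi=\gen\psi$. Choose $k$ such that $\mf n_0=\gen{J_\psi^k}$ is small. Let $B\le\Z/q$ be the group of weights on which $\psi$ acts trivially. For a coset $\alpha$ of $B$ put $A_\alpha=\bigoplus_{s\in\alpha}A_s$, and define $W_\alpha$ likewise. These are the eigenspaces of $\psi$, so they are invariant under $C_P(\psi)$ and $\Sigma$. Also $J_\psi=\sum_{\alpha\ne B}A_\alpha A$.

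\smallskip
\emph{Step 2: there is $\mf f\in\cF$ with $W_\beta\mf f\subseteq W\mf n_0$ for all cosets $\beta\not\subseteq S$.} By Lemma~\ref{lem:generic}, the ideal $\prod_{\tau\notin\Psi}J_\tau$ is not negligible. Modulo $J_\psi$, the ideal $J_\tau$ is generated by the $A_b$ for which $b\in B$ and $\tau$ acts nontrivially in weight $b$. So we can choose such a weight $b_\tau$ for each $\tau\notin\Psi$ in such a way that $\mf d=\prod_\tau(A_{b_\tau}A)$ is not negligible.

No element outside $\Psi$ acts trivially in all the weights $b_\tau$, so these generate $B$. Hence, from any weight in $\beta$, we reach a weight outside $S$ by adding each $b_\tau$ fewer than $q$ times. As $A$ is commutative, $W_\beta\mf d^q=0$. Thus the annihilator $\mf b$ of $W_\beta$ is not negligible, and $\gen{\mf b^{2k}}\in\cF$. By Lemma~\ref{lem:C}(i), $\gen{\mf b^{2k}}\subseteq\mf b+\mf n_0$. Let $\mf f$ be the product of these ideals over all $\beta\not\subseteq S$.

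\smallskip
\emph{Step 3: a common subideal.} Let $T$ be the set of cosets $\alpha$ for which $A_\alpha A$ is not small. Note that $B\in T$. For $\alpha\in T$ choose a non-small ideal
\[
\mf b_\alpha=A_\alpha A_{\alpha_1}\cdots A_{\alpha_j}A\qquad(\alpha_i\neq B)
\]
with $j\ge0$ maximal; necessarily $j<k$. Then $\mf b_\alpha J_\psi$ is small. Let $\mf n$ be a small $\Delta$-invariant ideal containing $\mf n_0$ and all $\mf b_\alpha J_\psi$. Since $A=A_B+J_\psi$, the element $\psi$ acts on the image of $\mf b_\alpha$ in $A/\mf n$ as a power of $\omega$. By Lemma~\ref{lem:C}(ii),
\[
\mf c:=\mf b_B\prod_{\alpha\in T}\gen{\mf b_\alpha}\ \subseteq\ \bigcap_{\alpha\in T}(A_\alpha A+\mf n).
\]
Moreover $\gen{\mf c}=\gen{\mf b_B}\prod_\alpha\gen{\mf b_\alpha}\in\cF$.

\smallskip
\emph{Step 4: conclusion.} Suppose that for every coset $\beta$ there is $\alpha\in T$ with $\beta+\alpha\not\subseteq S$. Then
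\[
W_\beta\mf c\mf f\subseteq W_{\beta+\alpha}\mf f+W\mf n\subseteq W\mf n
\]
for all $\beta$, so $W\gen{\mf c}\mf f\subseteq W\mf n$. Choose $j$ and $\mf f'\in\cF$ with $\mf n^j\mf f'=0$. Then $(\gen{\mf c}\mf f)^j\mf f'$ annihilates $W$ and is therefore zero. This contradicts $0\notin\cF$.

Hence there is $\beta$ with $\beta+\alpha\subseteq S$ for all $\alpha\in T$, and so $|T||B|\le r$. In particular $B\ne\Z/q$, that is, $\psi\ne1$. The ideal $\mf n_0+\sum_{\alpha\notin T}\gen{A_\alpha}$ is therefore both good and small. This contradiction proves the theorem.\qed

\section{Weight spaces that satisfy a polynomial identity}\label{sec:PI}

A ring is \emph{PI} if it satisfies a multilinear identity over $\Z$ in which some coefficient is $1$. We use the following facts; see \cite{Row} for background.
\begin{itemize}
\item[(R1)] A sum of finitely many PI left ideals of a ring is PI (Rowen; more generally, see \cite{Kep}).
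\item[(R2)] A finitely generated PI ring has finitely many minimal primes, and their intersection is nilpotent \cite{Bra}. A prime PI ring is an order in a central simple algebra (Posner).
\item[(R3)] A prime ring has no nonzero nil left ideal that is PI (Levitzki).
\item[(R4)] Let $\K$ be an algebraically closed field, and consider a $\K$-algebra of dimension less than $|\K|$. Its Jacobson radical is nil, and its simple modules have endomorphism ring $\K$ \cite{Ami}.
\end{itemize}

Let $(\cO G)_0$ be the subalgebra of $\cO G$ fixed by $\sigma$. It acts on each weight space of a module. Consider the polynomial
\[
F(u,v_1,\dots,v_q)=\sum_{\pi\in\operatorname{Sym}\{0,\dots,q\}}\operatorname{sgn}(\pi)\,u^{\pi(0)}v_1u^{\pi(1)}\cdots v_qu^{\pi(q)}.
\]
By linearization, a ring that satisfies $F=0$ is PI. For $\psi\in\Sigma$, the subgroup $[G,\psi]$ is generated by
\begin{equation}\label{eq:X}
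\cX=\{(\psi^{-1})^g\psi^h: g,h\in G\}.
\end{equation}
This set is $\Gamma$-invariant, is closed under inversion and contains $1$.

\begin{pps}\label{pps:PI}
Let $G$ be admissible, $U$ a module and $\psi\in\Sigma$. Suppose that the image of $(\cO G)_0$ in $\End(U_s)$ satisfies $F=0$ for every weight $s$ in which $\psi$ acts nontrivially. Then $[G,\psi]$ induces on $U$ a group of bounded derived length.
\end{pps}

\begin{proof}
We may assume that $G$ acts faithfully, and we fix $q$, $\psi$ and one of the two cases. We use Amitsur's device of passing to a direct product. Index the factors by all examples $(G,U)$, up to isomorphism, together with an infinite sequence of elements of $G$. Let $\mathbf G$ and $\cO^*$ be the products of the groups and of the coefficient rings. The sequences define \emph{generic} elements $g_1,g_2,\ldots\in\mathbf G$. A relation among these holds for arbitrary elements of every example.

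Let $\Lambda$ be the $\cO^*$-span of $\mathbf G\Sigma$ in $\prod\End(U)$. Define $\cX\subseteq\mathbf G$ by \eqref{eq:X}, and let $\mathbf P=\gen\cX$.

Let $e_s\in\Lambda$ be the projection onto a weight $s$ in which $\psi$ acts nontrivially. By hypothesis $e_s\Lambda e_s$ is PI. So is $\Lambda e_s$, which maps onto it with a kernel of square zero. For $x=(\psi^{-1})^g\psi^h$ we have $x-1\in\sum_s(\Lambda e_sg+\Lambda e_sh)$, so $\Lambda(x-1)$ is PI by (R1). Taking $g,h$ generic, we obtain a single multilinear identity, of degree $\kappa$ say, which holds in $\Lambda(x-1)$ for all $x\in\cX$.

A full matrix algebra of size greater than $\kappa$ does not satisfy this identity. By the density theorem, $x-1$ therefore has rank at most $\kappa$ in every absolutely irreducible representation of a subring of $\Lambda$ containing $x$.

\smallskip
\emph{Step 1: there is $f$ such that, for every finite $Y\subseteq\mathbf P^{(f)}$, the set $\{y-1:y\in Y\}$ is nilpotent.} Let $H$ be generated by a finite $\varphi$-invariant subset of $\cX$. By (R1), the subring of $\Lambda$ generated by $H$ is PI. By (R2), $H$ has finitely many finite-dimensional irreducible representations over algebraically closed fields whose common kernel is congruent to $1$ modulo a nilpotent ideal of this subring.

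By Lemma~\ref{lem:linear}(i), $H$ is virtually soluble. Its nilpotent quotients then have bounded derived length, and $H$ is residually nilpotent, so $H$ is soluble. By Lemma~\ref{lem:linear}(ii), the representations have dimension at most $4\kappa$. By Zassenhaus's theorem on soluble linear groups, they are trivial on $H^{(f)}$ for some $f$ depending only on $\kappa$. Every finite subset of $\mathbf P^{(f)}$ lies in such an $H^{(f)}$, and the claim follows.

\smallskip
\emph{Step 2: simple modules.} Let $\cO^*\to\K$ be a homomorphism to an algebraically closed field with $|\K|>|\Lambda|$, and let $V$ be a simple module for $\Lambda_\K=\Lambda\otimes_{\cO^*}\K$. We show that $\mathbf P^{(f)}$ acts trivially on $V$.

Let $a\in\mathbf P^{(f)}$ be a product of $l$ elements of $\cX$, and let $Q$ be its normal closure in $\mathbf G\gen\varphi$. Take $k$ from Lemma~\ref{lem:margin} for $c=4nl\kappa$. Let $y_1,\dots,y_{2^k}$ be left-normed commutators in conjugates of $a$, and let $Y$ be the union of their $\gen\varphi$-orbits.

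For $y\in Y$, the operator $y-1$ has rank at most $2l\kappa$ on $V$. These operators form a nilpotent set, and they map $V$ into a subspace of dimension less than $c2^k$. So every monomial in them of length at least $c2^k$ annihilates $V$. By Lemma~\ref{lem:margin}, applied to the image of $\gen Y$ in each factor, every component of $\delta_k(y_1,\dots,y_{2^k})-1$ is a linear combination of such monomials. Only finitely many monomials are nonzero in $\Lambda$, so the element itself is an $\cO^*$-linear combination of them. It therefore annihilates $V$. Since $Q$ is locally nilpotent, Lemma~\ref{lem:multi} shows that its image in $\GL(V)$ is soluble.

Suppose this image is nontrivial, and take $z\ne1$ in the last nontrivial term of its derived series. The $\mathbf G\Sigma$-conjugates of $z-1$ are commuting nilpotent operators of the same finite rank $t$, so any product of $t+1$ of them vanishes. Their common kernel is then a nonzero submodule, hence equal to $V$. This contradicts $z\neq1$.

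\smallskip
\emph{Step 3: $a-1$ lies in every prime ideal of $\Lambda$, for $a\in\mathbf P^{(f)}$.} Suppose that some $u\in\Lambda(a-1)$ is not nilpotent, and choose a prime ideal containing no power of $u$. The quotient by it is torsion-free over the image of $\cO^*$, which is a domain. Embedding this domain in a field $\K$ as in Step 2, we see that $u$ is not nilpotent in $\Lambda_\K$. But $u$ lies in the Jacobson radical of $\Lambda_\K$ by Step 2, contradicting (R4). So $\Lambda(a-1)$ is nil. It is PI by (R1), and (R3) gives the claim.

\smallskip
\emph{Step 4: conclusion.} Let $a_0$ be the value of $\delta_f$ on $2^f$ products of two elements of $\cX$, all formed from distinct generic elements. Put $a_{j+1}=[a_j,a_j^{h_j}]$, where the $h_j$ are further generic elements. Then $a_{j+1}-1$ lies in the square of the ideal generated by $a_j-1$. If no $a_j$ were trivial, an ideal maximal among those containing no $a_j-1$ would be prime, contrary to Step 3. So $a_t=1$ for some $t$. By Step 1 there is $c$ with $(a_j-1)^c=0$ for all $j\le t$.

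Now consider a single example. Let $E_j$ be the subgroup generated by all values that $a_j$ takes in it. These subgroups are normal in $\Gamma$. We have $E_t=1$, and $E_0=[G,\psi]^{(f)}$ by Lemma~\ref{lem:multi}. Modulo $E_{j+1}$, each value of $a_j$ has abelian normal closure, and in case (II) this closure has exponent at most $pc$. By Lemma~\ref{lem:fitting}, every $E_j/E_{j+1}$ has bounded derived length.
\end{proof}

\section{Restatement and proof of Theorem~\ref{thm:B}}\label{sec:main}

The heart of Theorem~\ref{thm:B} is the case of $p$-groups, which we restate.

\begin{thm}\label{thm:P}
Let $G$ be a finite $p$-group with an automorphism $\varphi$ such that $\varphi^n=1$ and $|C_G(\varphi)|\le m$. Then the derived length of $G$ is bounded in terms of $m$ and $n$.
\end{thm}

We argue by induction on $n$. Throughout the section we may therefore assume that
\begin{equation}\label{eq:ind}
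G/[G,\psi]\text{ has bounded derived length whenever }1\ne\psi\in\Sigma.
\end{equation}

\subsection{Modules with a missing weight}

\begin{pps}\label{pps:M}
Let $G$ be admissible and let $W$ be a module with at most $r$ weights, where $r<q$. Then $G$ induces on $W$ a group of bounded derived length.
\end{pps}

We first note a formal consequence.

\begin{lem}\label{lem:thin}
Suppose Proposition~\ref{pps:M} holds for $r-1$. Let $M$ be a $b$-thin module with at most $r-1$ weights different from $0$. Then $G^{(f)}$ acts trivially on $M$ for some $f$ depending only on $b,m,n,N$.
\end{lem}

\begin{proof}
The group $G$ acts trivially on every composition factor of $M$, and at most $b$ of these have $0$ as a weight. So $M$ has a series of length at most $2b+1$ in which each factor is trivial for $G$ or has at most $r-1$ weights. Apply Lemma~\ref{lem:std}(iii).
\end{proof}

We prove Proposition~\ref{pps:M} by induction on $r$, the case $r=0$ being empty. In the next five lemmas $W$ has at most $r$ weights, and the proposition is assumed for $r-1$. The letter $f$ denotes a sufficiently large integer depending only on $m,n,N$ and on the parameters $b,e$ where these occur. The group $\Gamma$ acts on $\End_\cO(W)$ by conjugation, and $[M,G]$ denotes the span of all $x^g-x$ with $x\in M$ and $g\in G$.

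\begin{lem}\label{lem:ab}
Let $L\subseteq\End_\cO(W)$ be a $\Gamma$-invariant Lie subalgebra, and let $M$ be a $\Gamma$-invariant, $b$-thin abelian ideal of $L$. Then the ideal of $L$ generated by $[M,G^{(f)}]$ is nilpotent on $W$, of index depending only on $q$.
\end{lem}

\begin{proof}
Let $E=\cO[\varepsilon_1,\dots,\varepsilon_t]/(\varepsilon_1^2,\dots,\varepsilon_t^2)$, with $t$ arbitrary. The operators $1+x\varepsilon_i$ on $W\otimes E$, for $x\in L$, generate a $p$-group $X$ normalized by $\Gamma$. For $y\in M\otimes E$ we have
\begin{equation}\label{eq:eps}
(1+x\varepsilon_i)^{-1}y(1+x\varepsilon_i)=y+[y,x]\varepsilon_i.
\end{equation}
So $X\rtimes\Gamma$ normalizes the commutative algebra $A$ generated by $M\otimes E$. Let $\mf a_1,\dots,\mf a_c$ be the ideals given by Theorem~\ref{thm:comm} for this group and the module $W\otimes E$.

If $A/\mf a_i\ne0$, one of its weights is $0$. So the image of $M$ in $A/\mf a_i$ has at most $r-1$ other weights. By Lemma~\ref{lem:thin}, $[M,G^{(f)}]$ lies in $\mf a=\bigcap_i\mf a_i$, and $\mf a^c=0$. By \eqref{eq:eps}, $\mf a$ contains $[y,x_1,\dots,x_j]\varepsilon_{i_1}\cdots\varepsilon_{i_j}$ for all $y\in[M,G^{(f)}]$ and $x_1,\dots,x_j\in L$. Multiply $c$ such elements, using pairwise distinct variables $\varepsilon_i$. As $f$ and $c$ do not depend on $t$, the lemma follows.
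\end{proof}

The second half of the next proof adapts to permanents the integrality argument of Razmyslov and Zubrilin for Capelli identities \cite{Zub}.

\begin{lem}\label{lem:heis}
Let $M\subseteq\End_\cO(W)$ be a $\Gamma$-invariant Lie subalgebra such that $[M,M]$ commutes with $M$ and with $G$. Then $[[M,G^{(f)}],M]$ is nilpotent of index $q^3+1$.
\end{lem}

\begin{proof}
Let $A$ be the commutative unital algebra generated by $[M,M]$, and let $\mf z$ be its ideal generated by $[[M,G^{(f)}],M]$. Put $\beta(x,y)=yx-xy$. Write $x^u$ for the action of $u\in\cO G$ on $M$, and let $u\mapsto u^*$ be the linear extension of inversion in $G$. Then $\beta(x^u,y)=\beta(x,y^{u^*})$.

We may assume $W\ne0$. Let $S$ be its set of weights. Then $B=\{s:S+s=S\}$ is a proper subgroup of $\Z/q$. Fix $s\notin B$. Let $\mf p_0=A$, and let $\mf p_j$ be the ideal generated by the permanents
\[
\per(x_1,\dots,x_j;y_1,\dots,y_j):=\per\bigl(\beta(x_i,y_k)\bigr)_{i,k}\qquad(x_i\in M_s,\ y_k\in M).
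\]

Choose $w\in S$ with $w+s\notin S$, so that $W_wM_s=0$. For $v\in W_w$ and $a\in A$, moving the $x_i$ to the left gives
\[
v\,a\,y_1\cdots y_q\,x_1\cdots x_q=v\,a\per(x_1,\dots,x_q;y_1,\dots,y_q).
\]
If $a$ and the $y_k$ are homogeneous with weights adding up to $0$, then $vay_1\cdots y_q\in W_w$ and the left side vanishes. As $qs=0$, this shows that the weight $0$ part of $\mf p_q$ annihilates $W_w$. Any $q$ weights have a nonempty subsequence with sum $0$, so $W_w\mf p_q^q=0$.

Consequently $\mf p_q^q$ annihilates the smallest $M$-invariant submodule $W'$ containing $W_w$. The module $W/W'$ has fewer than $r$ weights, so $G^{(f)}$ acts trivially on it and $W\mf z\subseteq W'$. Therefore
\begin{equation}\label{eq:zp}
\mf z\,\mf p_q^q=0.
\end{equation}

Let $\mf r_s$ be the ideal generated by all $\beta(x^z,y)$, where $x\in M_s$, $y\in M$ and $z$ is a value of $F$ on $(\cO G)_0$. We claim that
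\begin{equation}\label{eq:rp}
\mf r_s\mf p_j\subseteq\mf p_{j+1}\qquad(0\le j<q).
\end{equation}
This is clear for $j=0$. For $j\ge1$, expansion along a column gives, modulo $\mf p_{j+1}$,
\[
\sum_{i=0}^j\beta(x_i,y_0)\per(x_0,\dots,\widehat{x_i},\dots,x_j;y_1,\dots,y_j)\equiv0.
\]
Let $u\in(\cO G)_0$ and let $t$ be a formal variable. Apply $1-tu$ to each of $x_1,\dots,x_j$, and apply $(1-tu^*)^{-1}$ to $y_0$. The summands with $i\ge1$ become polynomials in $t$ of degree less than $j$. The permanent in the summand $i=0$ becomes $\sum_{k=0}^ja_kt^k$, where $a_0=\per(x_1,\dots,x_j;y_1,\dots,y_j)$. The coefficient of $t^q$ now gives
\[
a_0\,\beta(x_0^{u^q},y_0)\equiv-\sum_{k=1}^ja_k\,\beta(x_0^{u^{q-k}},y_0).
\]
This holds for all $x_0\in M_s$ and $y_0\in M$, with the same $a_k$. We may therefore use it to replace the factor $u^q$ in every monomial of $a_0\beta(x^{F(u,v_1,\dots,v_q)},y)$. Replacing $u^q$ by $u^{q-k}$ in the alternating sum $F$ gives zero, and \eqref{eq:rp} follows.

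Put $\mf r=\sum_{s\notin B}\mf r_s$, a $\varphi$-invariant ideal. By \eqref{eq:zp} and \eqref{eq:rp}, $\mf z\,\mf r^{q^3}=0$. Choose $1\ne\psi\in\Sigma$ acting trivially in exactly the weights in $B$. The module
\[
U=M/\{x\in M:\beta(x,M)\subseteq\mf r\}
\]
satisfies the hypothesis of Proposition~\ref{pps:PI}. Together with \eqref{eq:ind}, this shows that $G^{(f)}$ acts trivially on $U$. Hence $\mf z\subseteq\mf r$ and $\mf z^{q^3+1}=0$.
\end{proof}

\begin{lem}\label{lem:sol}
Let $L\subseteq\End_\cO(W)$ be a $\Gamma$-invariant, $b$-thin Lie subalgebra of derived length at most $e$. Then $[L,G^{(f)}]$ is nilpotent of index depending only on $q$ and $e$.
\end{lem}

\begin{proof}
We may use the following reductions a fixed number of times.
\begin{itemize}
\item[(a)] Replace $G$ by $G^{(f)}$.
\item[(b)] Given an invariant ideal $Y$ of $L$ that is nilpotent of index depending only on $q$, replace $W$ by $\bigoplus_iWY^i/WY^{i+1}$ and $L$ by its image. In this way $Y$ becomes zero.
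\item[(c)] If $G$ centralizes an invariant ideal $Z$ of $L$, replace $L$ by $C_L(Z)$.
\end{itemize}
For (c), note that $[L,G]\subseteq C_L(Z)$ and $[L,G^{(f+1)}]\subseteq[[L,G],G^{(f)}]$.

For $e\le1$ the claim is Lemma~\ref{lem:ab}. Let $e\ge2$. Apply Lemma~\ref{lem:ab} to $L^{(e-1)}$ and then use (b), (a) and (c). After this, $L^{(e-1)}$ commutes with $L$ and with $G$. Put $M=L^{(e-2)}$. By Lemma~\ref{lem:heis}, (b) and (a), we may assume that $[M,G]$ lies in the centre of $M$, which is an abelian ideal of $L$. By Lemma~\ref{lem:ab}, (b) and (a), we may then assume that $[[M,G],G]=0$. Now $G'$ centralizes $M$. Reductions (a) and (c) replace $L$ by $C_L(M)$, which has derived length at most $e-1$. Induction on $e$ completes the proof.
\end{proof}

For a normal subgroup $K$ of $\Gamma$ contained in $G$, let $\nu(K)$ be the least $t$ with $WI(K)^t=0$. The next two lemmas are the comparisons mentioned in the introduction.

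\begin{lem}\label{lem:K}
There is $c=c(n)$ such that $\nu([K,G^{(f)}])\le\frac{c}{c+1}\,\nu(K)+c$ for all such $K$.
\end{lem}

\begin{proof}
Let $c$ be the index given by Lemma~\ref{lem:sol} for $e=d(n)$, and put $W^i=WI(K)^i$. For every $j$, the truncated Lie algebra $L=\bigoplus_{i=1}^c(K_i/K_{i+1})\otimes\cO$ acts on the module $\bigoplus_{i=0}^cW^{j+i}/W^{j+i+1}$, with the class of $x\in K_i$ acting as $x-1$. The algebra $L$ is $c\rho$-thin, and $c$ was chosen independently of this parameter.

By Lemma~\ref{lem:Lstar}, a bounded term of the derived series of $G$ acts trivially on $L/L^*$. Applying Lemma~\ref{lem:sol} to the image of $L^*$, we find that $[L,G^{(f)}]$ acts nilpotently of index $c$. This submodule contains the image of $[K,G^{(f)}]$ in degree one. Hence
\[
W^jI([K,G^{(f)}])^c\subseteq W^{j+c+1}\quad\text{for all }j,
\]
and the inequality follows.
\end{proof}

\begin{lem}\label{lem:A}
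There is $c=c(n)$ such that $\nu([K,G^{(f)}])\le c\,\nu(K')$ for all such $K$.
\end{lem}

\begin{proof}
By passing to $\bigoplus_iWI(K')^i/WI(K')^{i+1}$, it suffices to prove that $\nu([K,G^{(f)}])\le c$ when $K'$ acts trivially on $W$. Let $A$ be the commutative algebra spanned by the image of $K$, and apply Theorem~\ref{thm:comm}. It is enough to show that $G^{(f)}$ centralizes the image $\bar K$ of $K$ in each nonzero quotient $\bar A=A/\mf a_i$. In $\bar A$ we have $J_\psi^c=0$ for some $\psi\ne1$.

Let $y_1,\dots,y_{2^k}$ be products of two elements of the set $\cX$ from \eqref{eq:X}, and let $Q$ be generated by their $\gen\varphi$-orbits. The ideal $J_Q$ of $\bar A$ lies in a sum of $2^{k+2}n$ conjugates of $J_\psi$. Hence $J_Q^{2^t}=0$ for $t=k+2+\lceil\log_2(nc)\rceil$. Put
\[
\bar K(j)=\bar K\cap(1+J_Q^{2^j}).
\]
The group $Q$ centralizes $\bar K/\bar K(0)$. The map $x\mapsto x-1$ embeds $\bar K(j)/\bar K(j+1)$ in $J_Q^{2^j}/J_Q^{2^{j+1}}$. The $\cO$-span of the image is a module for $Q\gen\varphi$. It has at most $r-1$ weights different from $0$, being a section of $\bar A$. It is $\rho$-thin, being spanned by the image of a $\varphi$-invariant abelian section of $G$.

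By Lemma~\ref{lem:thin}, $Q^{(f_0)}$ centralizes all these factors, with $f_0$ independent of $k$. So $Q$ induces on $\bar K$ a group of derived length at most $f_0+\lceil\log_2(t+1)\rceil$. For a suitable bounded $k$ this is at most $k$, and then $\delta_k(y_1,\dots,y_{2^k})$ centralizes $\bar K$. By Lemma~\ref{lem:multi}, so does $[G,\psi]^{(k)}$. Now use \eqref{eq:ind}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pps:M}]
Choose $f$ and $c$ that work in both Lemma~\ref{lem:K} and Lemma~\ref{lem:A}. Put $H=G^{(f)}$, $\nu_j=\nu(\gamma_j(H))$ and $\lambda=c/(c+1)$. Lemma~\ref{lem:K} gives $\nu_{j+1}\le\lambda\nu_j+c$. Since $\gamma_j(H)'\le\gamma_{2j}(H)$, Lemma~\ref{lem:A} gives $\nu_{j+1}\le c\nu_{2j}$. Therefore
\[
\nu_{j+1}\le c\,\nu_{2j}\le c\lambda^{j-1}\nu_{j+1}+c^2(c+1).
\]
Choose $j$ with $c\lambda^{j-1}\le1/2$. Then $\nu_{j+1}\le2c^2(c+1)$. So $\gamma_{j+1}(H)$ induces on $W$ a group of bounded nilpotency class, and the proposition follows.
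\end{proof}

\begin{lem}\label{lem:regular}
Theorem~\ref{thm:P} holds when $C_G(\sigma)=1$.
\end{lem}

\begin{proof}
If $q<n$, use the induction hypothesis for $\sigma$. Otherwise we are in case (I). By Proposition~\ref{pps:M}, some $H=G^{(f)}$ with $f$ bounded centralizes every $\Gamma$-invariant abelian section of $G$. In particular it centralizes $\gamma_2(H)/\gamma_4(H)$. Thus $\gamma_3(H)=\gamma_4(H)=1$.
\end{proof}

\subsection{Powerful groups}
In case (II), Proposition~\ref{pps:M} only controls sections of exponent $p$. It will reduce the problem to powerful groups, which we now treat. For a powerful $p$-group $K$ we use the following facts.
\begin{itemize}
\item[(P1)] The subgroups $K'$ and $K^{p^i}$ are powerful, $(K^{p^i})^{p^j}=K^{p^{i+j}}$, and $[K^{p^i},K^{p^j}]\le K^{p^{i+j+1}}$. Taking $p$-th powers induces epimorphisms $K^{p^i}/K^{p^{i+1}}\to K^{p^{i+1}}/K^{p^{i+2}}$ \cite{LM,KhB}.
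\item[(P2)] We have $(K^{p^i})'=(K')^{p^{2i}}$ \cite{Sha}.
\item[(P3)] The equation $x^p=1$ has exactly $|K:K^p|$ solutions in $K$ \cite{FA}.
\end{itemize}
The exponent estimate in the next proof follows Shalev and Khukhro \cite{Sha,KhB}. In their setting the group has bounded rank, whereas here only $C_K(\sigma)$ does.

\begin{lem}\label{lem:powerful}
Theorem~\ref{thm:P} holds for powerful groups.
\end{lem}

\begin{proof}
Let $K$ be powerful of exponent $p^e$, with $|C_K(\varphi)|\le m$. Put $l=2^n$, $i=\lceil e/(2^l+1)\rceil$ and $X=K^{p^i}$. By (P1), $X$ has class at most $2^l$. So $X^{(l)}$ can be identified with $L^{(l)}$, where $L$ is the Lie ring of the lower central series of $X$. Since $m!$ annihilates $C_L(\varphi)$, Theorem~\ref{thm:Lie}(i) shows that $X^{(l)}$ has bounded exponent. By (P2), $X^{(l)}=(K^{(l)})^{p^{2^li}}$. Thus $K^{(l)}$ has exponent $p^{e'}$ with
\[
e'\le\frac{2^l}{2^l+1}\,e+c(m,n).
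\]
Iterating, we find $k$ and $e_0\ge2$, depending only on $m$ and $n$, such that $K^{(k)}$ has exponent at most $p^{\lfloor e/2\rfloor}$ whenever $e\ge e_0$.

Put $D=C_K(\sigma)$. The epimorphisms in (P1) commute with $\sigma$, so they are surjective on its fixed points. It follows that $D\cap K^{p^j}=D^{p^j}$ for all $j$. In particular $D$ is powerful. We argue by induction on $\dim D/D^p$, which is at most $\rho$. The case $D=1$ is Lemma~\ref{lem:regular}.

Let now $p^e$ be the exponent of $D$. Then $\sigma$ has no nontrivial fixed points in $K^{p^e}$. By Lemma~\ref{lem:regular} we may factor out this subgroup, so that $K$ also has exponent $p^e$. If $e<e_0$, then $K$ has class less than $e_0$ by (P1). Otherwise put $s=\lfloor e/2\rfloor$. The subgroup $K^{p^s}$ is abelian. So it suffices to bound the derived length of the powerful group $\bar K^{(k)}$, where bars denote images modulo $K^{p^s}$.

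Take $x\in D$ of order $p^e$. Then $z=\bar x^{p^{s-1}}$ lies in $\bar D$ and satisfies $z^p=1$. Suppose $z=\bar y$ with $y\in K^{(k)}$. By (P1), $y^{p^{e-s}}=x^{p^{e-1}}\ne1$. This is impossible, since $y^{p^s}=1$ and $e-s\ge s$. Hence $D^*=\bar D\cap\bar K^{(k)}$, the centralizer of $\sigma$ in $\bar K^{(k)}$, contains fewer elements of order dividing $p$ than $\bar D$ does. By (P3),
\[
|D^*:(D^*)^p|<|\bar D:\bar D^p|\le|D:D^p|,
\]
and the induction hypothesis applies to $\bar K^{(k)}$.
\end{proof}

\subsection{Concluding the proof of Theorem~\ref{thm:B}}
It remains to produce the identity required in case (II).

\begin{lem}\label{lem:identity}
Let $G$ be as in Theorem~\ref{thm:P}. Then $D=C_G(\sigma)$ has a characteristic subgroup $D_1$ such that $(g\varphi)^N=1$ for all $g\in D_1$, where $N$ and $|D:D_1|$ are bounded in terms of $m$ and $n$.
\end{lem}

\begin{proof}
We may assume $D\ne1$. As $\varphi$ induces an automorphism of $p$-power order on $D$, we have $p\le m$. By \eqref{eq:rho}, every characteristic subgroup of $D$ is generated by $\rho$ elements. A $p$-group with this property has a powerful characteristic subgroup $E$ of index bounded in terms of $p$ and $\rho$ \cite{LM}. Write $E(i)=E^{p^i}$. At most $\rho$ of the epimorphisms in (P1) for $E$ fail to be injective.

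Let $p^b$ be the largest power of $p$ not exceeding $m$, and put $D_1=E(b+1)$. Let $g\in D_1$, and let $x\in E(i)\setminus E(i+1)$ commute with $g\varphi$. Since $g$ centralizes $E(i)/E(i+b+1)$, the image of $x$ in this section is fixed by $\varphi$. Hence $x^{p^b}\in E(i+b+1)$. So one of the epimorphisms starting at the levels $i,\dots,i+b-1$ is not injective. Repeating the argument with $x^{p^b}$, $x^{p^{2b}}$ and so on, we get $x^{p^{b\rho}}=1$. Apply this to $x=(g\varphi)^n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:P}]
With the notation of Lemma~\ref{lem:identity}, the descending sequence $(D\cap G^{(i)})D_1$ has boundedly many distinct terms. It therefore suffices to bound the derived length of $G^{(i)}/G^{(j)}$ when the terms for $i$ and $j$ coincide. In such a section every fixed point of $\sigma$ is the image of an element of $D_1$.

Replace $G$ by this section. For $g\in G$, the $p'$-part of $g\varphi$ is $G$-conjugate to $\sigma$. So $g\varphi$ is conjugate to an element of $C_G(\sigma)\varphi$, and $(g\varphi)^N=1$. Thus $G$ is admissible in case (II).

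By Proposition~\ref{pps:M} and Lemma~\ref{lem:thin}, some $H=G^{(f)}$ with $f$ bounded centralizes all $\Gamma$-invariant elementary abelian sections of $G$. By Lemma~\ref{lem:std}(iii), $H'$ centralizes all $\Gamma$-invariant abelian sections of exponent dividing $p^2$. Put $K=H''$ and $\bar K=K/K^{p^2}$. Then $K$ centralizes $\gamma_2(\bar K)/\gamma_4(\bar K)$, so $\bar K$ has class at most $2$. Now $H'$ centralizes $\bar K/\bar K'$ and $\bar K'$, so $H''$ centralizes $\bar K$. Hence $K'\le K^{p^2}$. The group $K$ is powerful, and Lemma~\ref{lem:powerful} finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
By the main theorem of \cite{Kh25}, the group $G$ has a soluble subgroup whose index and Fitting height are bounded in terms of $m$ and $n$. The soluble radical contains the core of this subgroup, so its index and Fitting height are bounded too. By Lemma~\ref{lem:std}(i), Theorem~\ref{thm:P} applies to each Sylow subgroup of each factor of its Fitting series.
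\end{proof}

\section{Applications of Theorem~\ref{thm:B}}\label{sec:app}

We write $\operatorname{Sol}(Q)$ for the soluble radical of a finite group $Q$. The first application strengthens a corollary in \cite{Kh25}, which answered a question of Hartley by producing a subgroup of finite index that has a finite normal series with locally nilpotent factors.

\begin{pps}
A locally finite group $G$ containing an element $g$ with finite centralizer is virtually soluble.
\end{pps}

\begin{proof}
Consider the finite subgroups $Q$ containing $g$. By Theorem~\ref{thm:B}, the index and the derived length of $\operatorname{Sol}(Q)$ are uniformly bounded. Choose $Q_0$ for which the index is largest. For $Q_0\le Q_1\le Q_2$ we have $\operatorname{Sol}(Q_2)\cap Q_1\le\operatorname{Sol}(Q_1)$, and equality holds by the choice of $Q_0$. So the union of the $\operatorname{Sol}(Q)$ over all $Q\ge Q_0$ is a soluble subgroup of finite index.
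\end{proof}

The corresponding argument for quotients is as follows.

\begin{lem}\label{lem:residual}
Let $\mathcal N$ be a family of normal subgroups of finite index in $G$ that is closed under finite intersections and has trivial intersection. Suppose that the index and the derived length of $\operatorname{Sol}(G/K)$ are uniformly bounded for $K\in\mathcal N$. Then $G$ is virtually soluble.
\end{lem}

\begin{proof}
Choose $K_0\in\mathcal N$ for which the index is largest, and let $H$ be the preimage of $\operatorname{Sol}(G/K_0)$. For $K\le K_0$ in $\mathcal N$ we have $\operatorname{Sol}(G/K)\le H/K$, and hence equality. So $H$ is soluble.
\end{proof}

\begin{pps}
A profinite group with a conjugacy class of positive Haar measure is virtually soluble.
\end{pps}

\begin{proof}
If the class of $g$ has measure $\mu>0$, then the centralizer of the image of $g$ in any continuous finite quotient has order at most $1/\mu$. Apply Theorem~\ref{thm:B} and Lemma~\ref{lem:residual}.
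\end{proof}

The last application allows automorphisms of infinite order.

\begin{pps}
Let $G$ be a finitely generated residually-$p$ group. If $R(\varphi)<p$ for some automorphism $\varphi$, then $G$ is soluble. Hence a finitely generated group that is residually-$p$ for infinitely many primes $p$ is soluble or has property $R_\infty$.
\end{pps}

\begin{proof}
Let $G$ be generated by $k$ elements, and let $Q$ be a finite $p$-group that is a quotient of $G$ by a characteristic subgroup. The twisted classes in $Q$ have $p$-power size and there are fewer than $p$ of them, so there is only one. Thus $\varphi$ is fixed-point-free on $Q$, and so is the $p'$-part of the automorphism that it induces. The order of this $p'$-part divides $|\GL_k(\F_p)|$. By Theorem~\ref{thm:B}, the derived length of $Q$ is bounded independently of $Q$.
\end{proof}

\section{Proof of Theorem~\ref{thm:A}, and final remarks}\label{sec:final}

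\begin{proof}[Proof of Theorem~\ref{thm:A}]
Suppose that $\varphi^k$ is conjugation by $g$, where $k\geq 1$. A normal subgroup has at most $k$ images under the powers of $\varphi$. So the $\varphi$-invariant normal subgroups of finite index have trivial intersection. Let $Q$ be the quotient by one of them.

As in \cite{Jab}, we bound the number of fixed points by Landau's argument. Let $c_1,\dots,c_l$ be the orders of the stabilizers of representatives of the twisted classes in $Q$, with $c_1=|C_Q(\varphi)|$. Then $l\le R(\varphi)$ and $\sum_i1/c_i=1$. For each $l$ this equation has finitely many solutions in positive integers. Hence $|C_Q(\varphi)|\le m$ for some $m$ depending only on $R(\varphi)$.

Since $\varphi$ commutes with $\varphi^k$, it fixes the image of $g$ in $Q/Z(Q)$. By Lemma~\ref{lem:std}(i) this image has order at most $m$, so $\varphi$ has order at most $km$ on $Q$. Theorem~\ref{thm:B} and Lemma~\ref{lem:residual} now show that $G$ is virtually soluble.
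\end{proof}

Residual finiteness cannot be dropped from Theorem~\ref{thm:A}, as the identity map of an infinite group with two conjugacy classes shows. Nor can ``soluble'' be replaced by ``nilpotent'': for $p\ge5$, the automorphism of $C_p\wr\Z$ constructed in \cite[Proposition~6.1]{LS} has finite order and Reidemeister number $2$.

Finally, the identity $(g\varphi)^N=1$ in case (II) does not bound the derived length on its own. It holds for the trivial automorphism of any group of exponent $N$, and Yang \cite{Yang} has constructed two-generator $2$-groups of arbitrarily large derived length that satisfy it with $N=8$. The bound on the number of fixed points is therefore needed in addition to the identity.

\end{document}
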